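\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,a4wide,hyperref}

\newcommand{\RE}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\gap}{gap}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}{Remark}

\title[Single-site dynamics of Ising spin glasses]{LDP and mean-field limit for the single-site dynamics of Ising spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

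\begin{abstract}
We study Ising spin glasses whose spins are updated one at a time, either at the rings of Poisson clocks (Glauber dynamics) or in a fixed order (systematic scan). For the Sherrington--Kirkpatrick model and for mixed $p$-spin models, started from a uniform configuration, we prove that the empirical measure of spin and field histories converges to the unique solution of the dynamical mean-field equations. This holds on every bounded time interval and at every temperature, zero included. As an application, we prove a conjecture of Dandi, Gamarnik, Pernice and Zdeborov\'a. At positive temperature we also obtain a full large deviation principle (LDP). The proofs treat the dynamics as a posterior distribution, for a prior under which the fields are Gaussian with a random covariance operator.
\end{abstract}

\maketitle

\section{Introduction}

A large mean-field spin glass, started from a random configuration, is expected to obey dynamical mean-field theory. According to this theory, each spin behaves like a single spin driven by a Gaussian noise and by a delayed reaction to its own past. The covariance of the noise and the memory kernel are fixed by self-consistency. The picture goes back to Sompolinsky and Zippelius \cite{SZ} and underlies the theory of aging \cite{CK}. For continuous spins under Langevin dynamics it has long been a theorem \cite{BG95,BG97,Gui97,BDG}.

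The Sherrington--Kirkpatrick (SK) model itself has Ising spins, and its natural dynamics changes one spin at a time. A mean-field description of this dynamics has been in use since Sommers \cite{Som}, but a proof has been missing. Grunwald \cite{Gru96} treated couplings without symmetry, and obtained a large deviation upper bound for the symmetric model. Dandi, Gamarnik, Pernice and Zdeborov\'a \cite{DGPZ} analysed a scan in which blocks of $\delta N$ spins are updated in parallel, sending first $N\to\infty$ and then $\delta\to0$. They conjectured that the true sequential dynamics has the same limit. The Gaussian noise and the linear reaction are still listed as unproved for the Glauber dynamics of the SK model in the recent paper \cite{Sza}.

The difficulty is easy to see heuristically. If two copies of the system differ at a fraction $\eps$ of the sites, their local fields differ by about $\sqrt\eps$, so new disagreements can appear at rate $\sqrt\eps$. The Gronwall argument which compares a diffusion with its time discretization is therefore unavailable. At zero temperature the update rule is not even continuous.

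In this paper we prove the mean-field limit without discretizing time. Our starting point is an idea of Andreis, Bassetti and Hirsch \cite{ABH}, developed for Bayesian neural networks. They describe a conditionally Gaussian system through its random covariance operator, prove an LDP under the prior at the level of that operator, and reach the posterior by an exponential tilt. We regard the spin dynamics as a posterior. Under the prior, every update is a fair coin toss, so the local fields are Gaussian given the spins. The likelihood is the product of the update probabilities.

A network has fresh weights in each layer, whereas here all updates use the same couplings. The covariance operator thus acquires a part which links different sites, and this part produces the reaction term. We use only the square root of the operator, so degenerate covariances cause no trouble in the LDP. We then bound the rate function from below by three non-negative terms, whose vanishing gives the mean-field equations. Uniqueness follows from the smoothness of Gaussian densities, and needs no smoothness of the update rule.

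Our contributions are as follows.
\begin{enumerate}
\item \textbf{Theorem~\ref{thm:LLN}} shows that the mean-field equations have exactly one solution, and that the empirical measure concentrates exponentially around it. It covers Glauber dynamics and the systematic scan, for mixed $p$-spin models, at all temperatures including zero.
\item \textbf{Theorem~\ref{thm:LDP}} gives a large deviation upper bound with an explicit rate function in the same generality, and the full LDP at positive temperature.
\item \textbf{Proposition~\ref{prop:block}} proves the conjecture of \cite{DGPZ}, and \textbf{Proposition~\ref{prop:energy}} identifies the limiting overlap and energy.
\end{enumerate}

Section~\ref{sec:model} defines the dynamics and the mean-field equations. The main results are in Section~\ref{sec:results} and their applications in Section~\ref{sec:appl}. Section~\ref{sec:ingredients} states the intermediate results, from which Section~\ref{sec:mainproofs} deduces the theorems. The intermediate results are proved in Section~\ref{sec:proofs}. The appendix contains three general large deviation tools and a table of notation.

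\section{The spin glass and the effective process}\label{sec:model}

\subsection{Single-site dynamics}
Fix $T>0$ and a non-zero polynomial $\xi(q)=\sum_{p=2}^P\gamma_p^2q^p$. The mixed $p$-spin Hamiltonian $H_N$ is the centered Gaussian function on $\{\pm1\}^N$ with $\E[H_N(\bs)H_N(\bs')]=N\xi(\bs\cdot\bs'/N)$. The SK model is the case $\xi(q)=q^2/2$. The local field at site $i$ is
\begin{equation}\label{eq:field}
h_i(\bs)=\tfrac12\big(H_N(\bs^{i,+})-H_N(\bs^{i,-})\big),
\end{equation}
where $\bs^{i,\pm}$ is $\bs$ with its $i$-th coordinate set to $\pm1$.

A \emph{schedule} is a list $\tau=(\tau_1\le\dots\le\tau_n)$ of $n\ge0$ times in $[0,T]$, which we also view as a set. A \emph{spin history} is a pair $x=(\tau,\s)$ with $\s=(\s_0,\dots,\s_n)\in\{\pm1\}^{n+1}$. It defines the left-continuous path
\[
\s(t):=\s_{\#\{k:\ \tau_k<t\}},\qquad t\in[0,T].
\]
A \emph{history} is a pair $\omega=(x,h)$ with $h\in\RE^n$. The histories form a Polish space $\Omega$, the disjoint union of its components with fixed $n$. The space $\CP(\Omega)$ of probability measures carries the weak topology, metrized by the bounded Lipschitz distance.

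The dynamics is the following. Site $i$ has a schedule $\tau^i$ of length $n_i$ and a uniform initial spin $\s^i_0$. These are independent of each other, across sites, and of the disorder. Write $\boldsymbol\s(t)=(\s^i(t))_{i\le N}$. At time $\tau^i_k$, site $i$ reads its field and draws a new spin,
\[
h^i_k=h_i\big(\boldsymbol\s(\tau^i_k)\big),\qquad \s^i_k\sim w(\,\cdot\,|\,\s^i_{k-1},h^i_k),
\]
where $w$ is a given Borel probability kernel. Simultaneous updates use independent draws. We denote by $\PP$ the joint law of the disorder and the dynamics, and we study
\[
\mu_N:=\frac1N\sum_{i=1}^N\delta_{(x^i,h^i)}\in\CP(\Omega).
\]

We work under three hypotheses.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} \textbf{Gaussian fields}: $(h_i(\bs))_{i,\bs}$ is a centered Gaussian family and, with $q=\bs\cdot\bs'/N$ and a constant $c$,
\[
\Big|\E[h_i(\bs)h_j(\bs')]-\delta_{ij}\xi'(q)-\frac1N\xi''(q)s_js_i'\Big|\le c\Big(\frac{\delta_{ij}}N+\frac1{N^2}\Big).
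\]
\item\label{H2} \textbf{Non-trivial update rule}: for all $\s,\s'\in\{\pm1\}$, the function $h\mapsto w(\s'|\s,h)$ is continuous at Lebesgue-almost every point, and is not almost everywhere zero.
\item\label{H3} \textbf{Schedules}: one of the following holds.
\begin{itemize}
\item[(G)] \emph{Glauber dynamics.} The $\tau^i$ are Poisson processes of rate one on $[0,T]$. Their law is denoted by $\pi$.
\item[(S)] \emph{Systematic scan.} $T$ is an integer and $\tau^i=(\theta_i,\theta_i+1,\dots,\theta_i+T-1)$. The numbers $\theta_i=\theta_i^N\in[0,1]$ are deterministic, and $N^{-1}\sum_i\delta_{\theta_i}$ converges to the uniform law. Here $\pi$ is the law of $(\theta,\dots,\theta+T-1)$ for uniform $\theta$.
\end{itemize}
\end{enumerate}
The large deviation lower bound uses one more.
\begin{enumerate}[label=(H\arabic*),start=4]
\item\label{H4} \textbf{Positive temperature}: $w>0$, and $\log w(\s'|\s,h)$ is Lipschitz in $h$.
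\end{enumerate}

\begin{remark}\label{rem:examples}
The fields \eqref{eq:field} satisfy \ref{H1} by Taylor's formula. So do the fields $h_i(\bs)=(J\bs)_i$, with $\xi(q)=q^2/2$, when $J$ is a GOE matrix with off-diagonal variance $1/N$. The heat-bath rule $w(\s'|\s,h)\propto e^{\beta\s'(h+h_{\rm ext})}$ satisfies \ref{H2} and \ref{H4} for every $\beta<\infty$ and every external field. Its zero-temperature limit and the Metropolis rule with $\beta>0$ satisfy \ref{H2}. The usual sequential scan is {\rm(S)} with $\theta_i=i/N$.
\end{remark}

\subsection{The mean-field equations}
Let $C$ be a measurable positive semidefinite kernel on $[0,T]^2$ with $C(t,t)=1$. Let $R(t,\cdot)$ be a finite signed measure on $[0,t)$, depending measurably on $t$. Set
\begin{equation}\label{eq:Km}
K_\tau:=\big[\xi'(C(\tau_k,\tau_l))\big]_{k,l\le n},\qquad m(t;x):=\int\xi''(C(t,s))\,\s(s)\,R(t,ds).
\end{equation}
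The \emph{effective process} of $(C,R)$ is the following random history. Draw $\tau\sim\pi$, then $G\sim\CN(0,K_\tau)$, and an independent uniform $\s_0$. For $k=1,\dots,n$ put
\begin{equation}\label{eq:effective}
h_k=G_k+m(\tau_k;x),\qquad \s_k\sim w(\,\cdot\,|\,\s_{k-1},h_k).
\end{equation}
The recursion is well defined, since $m(\tau_k;x)$ involves only $\tau$ and $\s_0,\dots,\s_{k-1}$. Below, $|\cdot|$ and $|\cdot|_1$ are the Euclidean and $\ell^1$ norms.

\begin{definition}\label{def:DMFT}
The pair $(C,R)$ \emph{solves the mean-field equations} if $K_\tau$ is $\pi$-a.s.\ invertible, $\E|K_\tau^{-1}G|_1<\infty$, and its effective process satisfies, for all $t,s\in[0,T]$,
\begin{equation}\label{eq:DMFT}
C(t,s)=\E[\s(t)\s(s)],\qquad R(t,\cdot)=\E\Big[\s(t)\sum_{k=1}^n(K_\tau^{-1}G)_k\,\delta_{\tau_k}\Big].
\end{equation}
\end{definition}

The second formula is the linear response of $\s(t)$ to a shift of the noise, written by Gaussian integration by parts as in \cite{EO,DGPZ}. In this form it makes sense for discontinuous rules. For the SK model, \eqref{eq:effective} is the equation $h(t)=G(t)+\int\s(s)R(t,ds)$ predicted for a random start; see \cite[Section~IV]{Sza}.

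\section{LDP for the empirical measure}\label{sec:results}

Section~\ref{ss:operator} introduces the covariance operator which enters the rate function. The law of large numbers and the LDP are stated in Sections~\ref{ss:LLN} and~\ref{ss:LDP}, and Section~\ref{ss:literature} relates them to earlier work.

\subsection{The covariance operator}\label{ss:operator}
Let $\kappa\in\CP(\Omega)$ have $x$-marginal $\nu$. Put $C_\nu(t,s):=\int\s(t)\s(s)\,d\nu$, and define $K_\tau$ by \eqref{eq:Km} with $C=C_\nu$. For an integer $r\ge1$, let $L^2_r(\kappa)$ be the Hilbert space of functions $y$ with $y(\omega)\in\RE^{n(\omega)}$ that vanish on $\{n>r\}$, with $\langle y,y'\rangle=\int y\cdot y'\,d\kappa$. Let $L^2_r(\nu)$ be the subspace of functions of $x$ alone. On $\{n\le r\}$ define
\begin{equation}\label{eq:S}
(Ky)(\omega):=K_\tau y(\omega),\qquad (Ay)(\omega):=\int A(x,x')y(\omega')\,\kappa(d\omega'),\qquad S:=K+A,
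\end{equation}
where
\[
A(x,x')_{kl}:=\xi''\big(C_\nu(\tau_k,\tau_l')\big)\,\s'(\tau_k)\,\s(\tau'_l).
\]
The operator $S=S_\kappa$ is bounded, self-adjoint and non-negative (Lemma~\ref{lem:positive}). Its restriction to $L^2_r(\nu)$ depends only on $\nu$, and the value of $\langle y,Sy\rangle$ does not change when $r$ is increased.

\subsection{The law of large numbers}\label{ss:LLN}

\begin{theorem}[Mean-field limit]\label{thm:LLN}
Assume \ref{H1}--\ref{H3}. The mean-field equations have exactly one solution $(C,R)$. Let $\mu_*$ be the law of its effective process. For every open set $U\ni\mu_*$,
\[
\limsup_{N\to\infty}\frac1N\log\PP(\mu_N\notin U)<0.
\]
\end{theorem}

By Borel--Cantelli, $\mu_N\to\mu_*$ almost surely, however the systems of different sizes are coupled. In particular the convergence holds for almost every realization of the disorder.

\subsection{Large deviations}\label{ss:LDP}
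Let $\Pi$ be the law of the following spin history. The schedule is a Poisson process of rate \emph{two} in case (G), and has law $\pi$ in case (S). Given the schedule, the spins $\s_0,\dots,\s_n$ are independent and uniform. Put $b=T$ in case (G) and $b=T\log2$ in case (S), and let
\[
V(\omega):=\sum_{k=1}^n\log w(\s_k|\s_{k-1},h_k)\in[-\infty,0].
\]
Write $\mu\in\CP(\Omega)$ as $\nu(dx)\mu_x(dh)$, and let $u(x)$ be the mean of $\mu_x$. With $\Ent$ denoting relative entropy, define
\begin{equation}\label{eq:I0}
I^0_r(\mu):=\Ent(\nu|\Pi)+\int_{\{n\le r\}}\Ent\big(\mu_x\,\big|\,\CN(u(x),K_\tau)\big)\,d\nu+\sup_{y\in L^2_r(\nu)}\Big\{\langle y,u\rangle-\frac12\langle y,Sy\rangle\Big\}.
\end{equation}
We set $I^0_r(\mu)=\infty$ unless $u$ is defined and square integrable on $\{n\le r\}$. In case (S) we also set it to $\infty$ unless $\tau$ has law $\pi$ under $\mu$. Finally,
\[
I^0:=\sup_rI^0_r,\qquad I(\mu):=I^0(\mu)-b-\int V\,d\mu .
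\]

\begin{theorem}[LDP]\label{thm:LDP}
Assume \ref{H1}--\ref{H3}.
\begin{enumerate}[label=(\roman*)]
\item $I$ is a good rate function, its only zero is $\mu_*$, and for every closed $F\subset\CP(\Omega)$,
\[
\limsup_{N\to\infty}\frac1N\log\PP(\mu_N\in F)\le-\inf_FI.
\]
\item If \ref{H4} also holds, then $(\mu_N)$ satisfies the full LDP with speed $N$ and rate function $I$.
\end{enumerate}
\end{theorem}

We do not prove the lower bound at zero temperature. It is not needed for Theorem~\ref{thm:LLN}.

\subsection{Literature review and comparison}\label{ss:literature}
For soft spins, Ben Arous and Guionnet \cite{BG95,BG97} introduced the strategy of comparing the averaged dynamics with non-interacting spins and studying the zeros of a rate function. We follow this strategy. More recent proofs for continuous spins, such as \cite{CCM,FMWW}, discretize time and rely on the stability of Lipschitz differential equations.

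Grunwald \cite{Gru96}, see also \cite{Gru98}, carried the large deviation approach over to the Glauber dynamics of the SK model at positive temperature. He already combined an LDP for the spins with a conditional LDP for the fields. For asymmetric couplings he proved a full LDP with a unique minimizer, and for symmetric couplings an upper bound. Theorem~\ref{thm:LDP} gives both bounds and a unique minimizer in the symmetric case. Our measure records the fields at the update times only, and we have not compared the two expressions for the rate function. MacLaurin \cite{Mac} proposed an autonomous equation for the one-time marginals; according to \cite{DGPZ}, it appears to be valid only at high temperature.

The closest rigorous result is \cite{DGPZ}. It allows zero temperature, but concerns the block approximation of the scan in the SK model. Its authors announced future work on the sequential limit and on Glauber dynamics, and we are not aware that this has appeared. Their later paper \cite{DGPZ26} is cited in \cite{Sza} as treating a related setting, which does not include this dynamics. Recent derivations of effective processes by methods of theoretical physics are in \cite{Sza,Kab}.

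From \cite{ABH} we take the scheme of covariance operator, prior LDP and tilt. That paper concerns feedforward networks and does not consider spin dynamics. Its neurons are conditionally independent, which corresponds to $A=0$ in \eqref{eq:S}.

\section{The sequential scan and macroscopic observables}\label{sec:appl}

\subsection{Block updates and sequential updates}
In \cite{DGPZ} the fields are $(J\bs)_i$ for a GOE matrix $J$. The new spin is $\mathsf c(\mathsf U,h)$, where $\mathsf U$ is uniform on $[0,1]$. It is assumed that the boundary of $\mathsf c^{-1}(1)$ is Lebesgue-null, and that both values have positive probability when $h$ is standard Gaussian. By Fubini's theorem and dominated convergence, \ref{H2} holds.

For $1/\delta\in\mathbb N$, their $\delta$-block scan is the dynamics with $\theta_i=\delta\lceil i/(\delta N)\rceil$. Call its empirical measure $\mu_{N,\delta}$. They compute the limit of the $(\s,h)$-marginal of $\mu_{N,\delta}$ as $N\to\infty$ and then $\delta\to0$, and conjecture that it also describes the sequential scan.

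\begin{proposition}\label{prop:block}
Assume \ref{H1} and \ref{H2}, and let $\mu_*$ be the limit in case {\rm(S)}. The empirical measure of the sequential scan converges to $\mu_*$ almost surely. Moreover, for every open $U\ni\mu_*$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\PP(\mu_{N,\delta}\notin U)=0.
\]
Hence the limit computed in \cite{DGPZ} is the limit of the sequential scan.
\end{proposition}

\begin{proof}
The first claim is Theorem~\ref{thm:LLN} with $\theta_i=i/N$. If the second fails, there are $\delta_j\to0$ and $N_1<N_2<\cdots$ with $\inf_j\PP(\mu_{N_j,\delta_j}\notin U)>0$. Use the $\delta_j$-block scan when $N=N_j$, and the sequential scan for all other $N$. Then $\max_i|\theta_i-i/N|\to0$, so (S) holds. This contradicts Theorem~\ref{thm:LLN}.
\end{proof}

\subsection{Overlap and energy}

\begin{proposition}\label{prop:energy}
Assume \ref{H1}--\ref{H3}. Almost surely, $\boldsymbol\s(t)\cdot\boldsymbol\s(s)/N\to C(t,s)$ uniformly on $[0,T]^2$. If the fields are given by \eqref{eq:field} and no two updates are simultaneous, then for every $t$, almost surely,
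\[
\frac1NH_N(\boldsymbol\s(t))\to\int f_t\,d\mu_*,\qquad f_t(\omega):=\sum_{k:\,\tau_k<t}(\s_k-\s_{k-1})h_k.
\]
\end{proposition}

\begin{proof}
The first claim follows from Theorem~\ref{thm:LLN} and Lemma~\ref{lem:C}. For the second, note that $H_N(\boldsymbol\s(t))-H_N(\boldsymbol\s(0))=N\int f_t\,d\mu_N$ and $H_N(\boldsymbol\s(0))\sim\CN(0,N\xi(1))$. The function $f_t$ is continuous outside the $\mu_*$-null set $\{t\in\tau\}$. So it suffices to check uniform integrability.

Fix the schedules and prescribe all the spins. By \ref{H1}, the covariance matrix of $(h^i_k/\sqrt{n_i})_{i,k}$ has norm $O(1)$ and trace $O(N)$. Hence $Y:=|h|^2/(n\vee1)$ satisfies $\int Y\,d\mu_N\le\rho$ except with probability $e^{N(c-\rho/c)}$, for a constant $c$. A union bound over the $2^{N+\sum n_i}$ prescriptions shows that $\int Y\,d\mu_N$ is almost surely bounded in $N$. So is $\int n^4\,d\mu_N$. Since $|f_t|\le2n\sqrt Y$, H\"older's inequality bounds $\int|f_t|^{4/3}d\mu_N$.
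\end{proof}

\section{Main ingredients for the proofs}\label{sec:ingredients}

From now on \ref{H1}--\ref{H3} are in force. The letter $c$ denotes a finite positive constant which does not depend on $N$ and may change from line to line. The symbol $\preceq$ is the order of quadratic forms. The results stated in this section are proved in Section~\ref{sec:proofs}.

\subsection{The LDP under the prior}\label{ss:prior}
Under the \emph{prior} $\PP^0$, the schedules are independent Poisson processes of rate two in case (G), and are unchanged in case (S). All the spins $\s^i_k$ are independent and uniform. The spin histories are independent of the disorder, and $h^i_k=h_i(\boldsymbol\s(\tau^i_k))$ as before. The measure $e^b\Pi$ is the product of $\pi$ and one half of the counting measure on $\s$. Therefore
\begin{equation}\label{eq:tilt}
\frac{d\PP}{d\PP^0}=\exp\Big(Nb+N\int V\,d\mu_N\Big).
\end{equation}

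Given the spin histories, let $g^i\sim\CN(0,\mathrm{Id}_{n_i})$ be independent, and set $\kappa_N:=N^{-1}\sum_i\delta_{(x^i,g^i)}$. Under $\PP^0$, the sequence $(\kappa_N)$ satisfies the LDP with good rate function
\[
\CJ(\kappa):=\Ent\big(\kappa\,\big|\,\Pi(dx)\,\CN(0,\mathrm{Id}_n)(dg)\big),
\]
where in case (S) we put $\CJ(\kappa)=\infty$ unless $\tau$ has law $\pi$. This is Sanov's theorem in case (G), and Proposition~\ref{prop:sanov} in case (S).

Fix $r$, and let $F_\rho$ be the closed set $\{\kappa:\int_{\{n\le r\}}|g|^2d\kappa\le\rho\}$. Since $\int2^{n/2}d\Pi<\infty$, Chebyshev's inequality and the entropy inequality give
\begin{equation}\label{eq:moment}
\PP^0(\kappa_N\notin F_\rho)\le e^{N(c-\rho/4)},\qquad \int|g|^2\,d\kappa\le4\CJ(\kappa)+c,
\end{equation}
with $c$ independent of $r$. For $\kappa\in\bigcup_\rho F_\rho$, regard $g\one_{\{n\le r\}}$ as an element of $L^2_r(\kappa)$, still denoted by $g$, and define
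\[
\Theta_r(\kappa):=\text{the law of }\big(x,\,S_\kappa^{1/2}g\big)\text{ under }\kappa .
\]
Let $\mu^{[r]}$ be the image of $\mu$ under the map which sets $h=0$ on $\{n>r\}$.

\begin{lemma}\label{lem:Theta}
Fix $r\ge1$.
\begin{enumerate}[label=(\alph*)]
\item Under $\PP^0$, the measures $\mu_N^{[r]}$ and $\kappa_N$ can be coupled, with the same spin histories, so that the following holds on $\{\kappa_N\in F_\rho\}$. The distance between $\mu_N^{[r]}$ and $\Theta_r(\kappa_N)$ is at most $c\sqrt{r\rho/N}$, and $\int|h|^2d\mu_N^{[r]}\le cr\rho$.
\item The restriction of $\Theta_r$ to $F_\rho$ is continuous at every $\kappa$ with $\CJ(\kappa)<\infty$.
\item For every $\mu$ one has $\inf\{\CJ(\kappa):\Theta_r(\kappa)=\mu^{[r]}\}=I^0_r(\mu)$. The infimum is attained when it is finite.
\end{enumerate}
\end{lemma}

\begin{proposition}[Prior LDP]\label{prop:prior}
Under $\PP^0$, the sequence $(\mu_N)$ satisfies the LDP with speed $N$ and good rate function $I^0$.
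\end{proposition}

\subsection{Zeros of the rate function and uniqueness}

\begin{proposition}\label{prop:zeros}
One has $I\ge0$. If $I(\mu)=0$, then $\mu$ is the law of the effective process of a solution of the mean-field equations.
\end{proposition}

\begin{proposition}\label{prop:unique}
The mean-field equations have at most one solution.
\end{proposition}

Both propositions use the fact that the noise $G$ is at least as unpredictable as a Brownian motion. This property, a form of Berman's local nondeterminism \cite{Ber}, is proved in Lemma~\ref{lem:nondeg}.

\section{Proofs of the main limiting results}\label{sec:mainproofs}

\subsection{Upper bound and mean-field limit: proofs of Theorems~\ref{thm:LDP}(i) and~\ref{thm:LLN}}
Let $\bar w\le1$ be the upper semicontinuous envelope of $w$ in the variable $h$. Define $\bar V$ from $\bar w$ as $V$ was defined from $w$. Then $V\le\bar V\le0$, and $\Phi(\mu):=\int\bar V\,d\mu$ is upper semicontinuous.

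If $I^0(\mu)<\infty$, then $\mu_x\ll\CN(u(x),K_\tau)$ for $\nu$-almost every $x$. The diagonal entries of $K_\tau$ equal $\xi'(1)>0$, so each $h_k$ has a density under $\mu_x$. By \ref{H2}, $\bar V=V$ holds $\mu$-almost surely. Hence $I=I^0-b-\Phi$ everywhere. It follows that $I$ is lower semicontinuous and $I\ge I^0-b$, so its level sets are compact. The upper bound now follows from \eqref{eq:tilt}, Proposition~\ref{prop:prior} and Proposition~\ref{prop:varadhan}.

Applied to the whole space, the upper bound gives $\inf I\le0$. The infimum is attained, and $I\ge0$ by Proposition~\ref{prop:zeros}. So $I$ has a zero. By the same proposition, the mean-field equations have a solution. By Proposition~\ref{prop:unique} the solution is unique, and hence so is the zero. Finally, if $U\ni\mu_*$ is open, then $\inf_{U^c}I>0$ by compactness of the level sets. This proves both statements. \qed

\subsection{Lower bound: proof of Theorem~\ref{thm:LDP}(ii)}
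Under \ref{H4}, $V$ is continuous and
\begin{equation}\label{eq:VLip}
|V(x,0)|\le cn,\qquad|V(x,h)-V(x,\tilde h)|\le c|h-\tilde h|_1 .
\end{equation}

\emph{Step 1: boundedly many updates.} Suppose that $\CJ(\kappa)<\infty$ and $\kappa(n\le r)=1$. We claim that for every open $O\ni\Theta_r(\kappa)$,
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\frac1N\log\PP(\mu_N\in O)\ge b+\int V\,d\Theta_r(\kappa)-\CJ(\kappa).
\end{equation}
Fix $\rho$ so large that $\kappa\in F_\rho$ and the exponent $c-\rho/4$ in \eqref{eq:moment} is below $-\CJ(\kappa)-1$. For an open $U\ni\kappa$, let
\[
E_N:=\{\kappa_N\in U\cap F_\rho,\ \max_in_i\le r\}.
\]
Then $\liminf N^{-1}\log\PP^0(E_N)\ge-\CJ(\kappa)$. In case (S), the condition on the $n_i$ is automatic. In case (G), condition on it, which has probability $\Pi(n\le r)^N$, and apply Sanov's theorem to the conditioned law.

On $E_N$ we have $\mu_N=\mu_N^{[r]}$. By \eqref{eq:VLip}, the map $\mu\mapsto\int V\,d\mu$ is continuous on the set of measures carried by $\{n\le r\}$ with $\int|h|^2d\mu\le cr\rho$. Given $\eps>0$, Lemma~\ref{lem:Theta}(a) and (b) therefore provide a set $U$ such that, on $E_N$ and for large $N$, we have $\mu_N\in O$ and $\int V\,d\mu_N\ge\int V\,d\Theta_r(\kappa)-\eps$. Now \eqref{eq:tilt} gives \eqref{eq:lower}. In case (S), the proof is complete by Lemma~\ref{lem:Theta}(c) with $r=T$.

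\emph{Step 2: case {\rm(G)}.} Let $I(\mu)<\infty$. Then $V$ is $\mu$-integrable, and so is $n$, because $\Ent(\nu|\Pi)<\infty$. Thus $\eps_r:=\nu(n>r)$ satisfies $r\eps_r\to0$. In this step the constants do not depend on $r$.

By Lemma~\ref{lem:Theta}(c), there is $\kappa^r$ with $\Theta_r(\kappa^r)=\mu^{[r]}$ and $\CJ(\kappa^r)\le I^0(\mu)$. Put $\tilde\kappa^r:=\kappa^r(\,\cdot\,|\,n\le r)$. Applying $f\log f\ge-1$ to the density of $\kappa^r$ on $\{n>r\}$, we get
\[
\CJ(\tilde\kappa^r)\le\frac{\CJ(\kappa^r)+\Pi(n>r)}{1-\eps_r}-\log(1-\eps_r)\le I^0(\mu)+o(1).
\]
The spaces $L^2_r(\kappa^r)$ and $L^2_r(\tilde\kappa^r)$ coincide and have proportional norms. The two kernels $C$ differ by at most $2\eps_r$. Hence the corresponding operators satisfy $\|S-\tilde S\|\le cr\eps_r$ for large $r$. By Cauchy--Schwarz, \eqref{eq:moment} and \eqref{eq:sqrt} below,
\[
\int\big|S^{1/2}g-\tilde S^{1/2}g\big|_1\,d\kappa^r\le\Big(\int n\,d\nu\Big)^{1/2}\Big(cr\eps_r\int|g|^2d\kappa^r\Big)^{1/2}\longrightarrow0 .
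\]
Consequently $\Theta_r(\tilde\kappa^r)\to\mu$, and $\int V\,d\Theta_r(\tilde\kappa^r)\to\int V\,d\mu$ by \eqref{eq:VLip}. Apply \eqref{eq:lower} to $\tilde\kappa^r$ and an open $O\ni\mu$, and let $r\to\infty$. \qed

\section{Additional results and proofs}\label{sec:proofs}

\subsection{Preliminary results}
For bounded non-negative operators on a Hilbert space,
\begin{equation}\label{eq:sqrt}
\|S^{1/2}-\tilde S^{1/2}\|\le\|S-\tilde S\|^{1/2}.
\end{equation}
Indeed, the square root is operator monotone, so $S\preceq\tilde S+\eps$ implies $S^{1/2}\preceq\tilde S^{1/2}+\sqrt\eps$.

\begin{lemma}\label{lem:positive}
On $L^2_r(\kappa)$ one has $0\preceq S\preceq PK$. In particular $\|S\|\le Pr\xi'(1)$ and
\[
|\langle y,Ay'\rangle|\le P\,\langle y,Ky\rangle^{1/2}\langle y',Ky'\rangle^{1/2}.
\]
\end{lemma}

\begin{proof}
The kernel of $A$ is bounded and $A(x,x')^\top=A(x',x)$, so $S$ is bounded and self-adjoint. Let $\omega^1,\dots,\omega^p$ be independent with law $\kappa$, and put
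\[
Y_{p,j}:=\sum_ky_k(\omega^j)\prod_{l\le p,\ l\ne j}\s^l(\tau^j_k),\qquad j=1,\dots,p.
\]
Integrating out the other copies gives
\[
\langle y,Ky\rangle=\sum_p\gamma_p^2\,p\,\E[Y_{p,1}^2],\qquad\langle y,Ay\rangle=\sum_p\gamma_p^2\,p(p-1)\,\E[Y_{p,1}Y_{p,2}].
\]
So $\langle y,Sy\rangle=\sum_p\gamma_p^2\,\E[(\sum_jY_{p,j})^2]$, which lies between $0$ and $P\langle y,Ky\rangle$. The last claim follows from $-PK\preceq A\preceq PK$ by polarization.
\end{proof}

Call $\nu$ \emph{regular} if $\nu(t\in\tau)=0$ for every $t$. Every $\nu\ll\Pi$ is regular.

\begin{lemma}\label{lem:C}
If $\nu_j\to\nu$ and $\nu$ is regular, then $C_\nu$ is continuous and $C_{\nu_j}\to C_\nu$ uniformly.
\end{lemma}

\begin{proof}
The map $(t,x)\mapsto\s(t)$ is continuous wherever $t\notin\tau$. By the continuous mapping theorem, $C_{\nu_j}(t_j,s_j)\to C_\nu(t,s)$ whenever $(t_j,s_j)\to(t,s)$. Both claims follow, since $[0,T]^2$ is compact.
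\end{proof}

\subsection{The prior: proofs from Section~\ref{ss:prior}}

\begin{proof}[Proof of Lemma~\ref{lem:Theta}]
(a) Under $\PP^0$ and given the spin histories, the fields $(h^i)_{i:\,n_i\le r}$ form a centered Gaussian vector. Let $\Sigma$ be its covariance matrix, and realize it as $\Sigma^{1/2}(g^i)_{i:\,n_i\le r}$. The points $(x^i,g^i)$ with $n_i\ge1$ are almost surely distinct. So $S_{\kappa_N}$ is the matrix with blocks $\delta_{ij}K_{\tau^i}+N^{-1}A(x^i,x^j)$. By \ref{H1}, every row of the symmetric matrix $\Sigma-S_{\kappa_N}$ has $\ell^1$ norm at most $cr/N$. Hence $\|\Sigma-S_{\kappa_N}\|\le cr/N$, and the claims follow from \eqref{eq:sqrt} and Lemma~\ref{lem:positive}.

(b) Let $\kappa_j\to\kappa$ in $F_\rho$, and mark with an index $j$ the objects built from $\kappa_j$. We work on $\{n\le r\}$. For every integer $\ell\ge0$,
\[
(S_j^\ell g)(x,g)=K_{j,\tau}^\ell\,g+v_j^\ell(x),
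\]
where $v_j^0=0$ and
\[
v_j^{\ell+1}(x)=K_{j,\tau}v_j^\ell(x)+\int_{\{n'\le r\}}A_j(x,x')\big(K^\ell_{j,\tau'}g'+v_j^\ell(x')\big)\,\kappa_j(dx',dg').
\]
We claim that $v_j^\ell$ is bounded uniformly in $j$, and that $v_j^\ell(x_j)\to v^\ell(x)$ whenever $x_j\to x$. Suppose this holds for $\ell$, and let $x_j\to x$. By Lemma~\ref{lem:C}, the integrand converges along every sequence $(x_j',g_j')\to(x',g')$ with $\tau'\cap\tau=\emptyset$. This condition holds for $\kappa$-almost every $x'$, because $\nu$ is regular. The integrands are uniformly integrable, because $\kappa_j\in F_\rho$. The extended continuous mapping theorem gives the claim for $\ell+1$.

Thus, for every polynomial $f$, the law of $(x,f(S_j)g)$ under $\kappa_j$ converges to the law of $(x,f(S)g)$ under $\kappa$. Choose $f$ within $\eps$ of the square root on $[0,Pr\xi'(1)]$. Then $\|f(S_j)g-S_j^{1/2}g\|\le\eps\sqrt\rho$ for all $j$, and likewise for $S$. Hence $\Theta_r(\kappa_j)\to\Theta_r(\kappa)$.

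(c) Let $\CJ(\kappa)<\infty$, and suppose that $\kappa$ has the same $x$-marginal $\nu$ as $\mu$. On $\{n\le r\}$ write $g=\bar g(x)+g^\circ$, where $\bar g$ is the conditional mean. Let $\kappa_x^\circ$ be the conditional law of $g^\circ$, and $\mu_x^\circ$ that of $h-u(x)$. The subspace $L^2_r(\nu)$ and its orthogonal complement are invariant under $S$, and $A$ vanishes on the complement. Therefore
\[
S^{1/2}g=S^{1/2}\bar g+K_\tau^{1/2}g^\circ .
\]
So $\Theta_r(\kappa)=\mu^{[r]}$ if and only if $S^{1/2}\bar g=u$ and $K_\tau^{1/2}$ maps $\kappa_x^\circ$ to $\mu_x^\circ$, almost everywhere on $\{n\le r\}$. By the chain rule,
\[
\CJ(\kappa)\ge\Ent(\nu|\Pi)+\int_{\{n\le r\}}\Ent\big(\kappa_x^\circ\,|\,\CN(0,\mathrm{Id})\big)\,d\nu+\frac12\|\bar g\|^2,
\]
with equality when $g$ is standard Gaussian on $\{n>r\}$.

The last two terms can be minimized separately. Entropy decreases under maps, so the integrand is at least $\Ent(\mu_x^\circ|\CN(0,K_\tau))$. Equality holds when the component of $g^\circ$ in $\ker K_\tau$ is an independent standard Gaussian vector. By the Riesz representation theorem,
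\[
\inf\Big\{\frac12\|\bar g\|^2:\ S^{1/2}\bar g=u\Big\}=\sup_{y\in L^2_r(\nu)}\Big\{\langle y,u\rangle-\frac12\langle y,Sy\rangle\Big\},
\]
and the infimum is attained when it is finite. This gives \eqref{eq:I0}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prior}]
By \eqref{eq:moment}, Lemma~\ref{lem:Theta}(b) and (c), and Proposition~\ref{prop:contraction}, the sequence $\Theta_r(\kappa_N)$ satisfies the LDP on $\{\mu:\mu=\mu^{[r]}\}$ with good rate function $I^0_r$. By Lemma~\ref{lem:Theta}(a), it is exponentially equivalent to $\mu_N^{[r]}$, which thus satisfies the same LDP \cite[Theorem~4.2.13]{DZ}. The components of $\Omega$ are open and closed, so $\mu\mapsto(\mu^{[r]})_r$ is a homeomorphism of $\CP(\Omega)$ onto the projective limit of these spaces. The Dawson--G\"artner theorem \cite[Theorem~4.6.1]{DZ} gives the LDP with good rate function $\sup_rI^0_r$.
\end{proof}

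\subsection{Non-degeneracy of the noise}\label{ss:nondeg}
We need the Cholesky factorization of a possibly singular $K_\tau$. Write $K_\tau=LL^\top$, where $L=L_\tau$ is lower triangular with non-negative diagonal, and its $k$-th column vanishes if $L_{kk}=0$. Call $k$ a \emph{pivot} if $L_{kk}>0$. Let $M=M_\tau$ be the inverse of the principal submatrix of $L$ on the pivots, padded with zeros. Then $M$ is lower triangular, $ML$ is the coordinate projection onto the pivots, and $LMh=h$ for $h$ in the range of $K_\tau$.

Set $B_\tau:=[1+\tau_k\wedge\tau_l]_{k,l\le n}$. This is the covariance of a vector with independent increments of variances $d_1=1+\tau_1$ and $d_k=\tau_k-\tau_{k-1}$, $k\ge2$. Put $\gap(\tau):=\min(1,d_1,\dots,d_n)$. For every interval $J\subset[0,T]$,
\begin{equation}\label{eq:gap}
\int3^n\gap(\tau)^{-3/4}\,\one_{\{\tau\cap J\ne\emptyset\}}\,d\pi\le c|J|.
\end{equation}
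In case (S) this is clear, since $\gap(\tau)=1$. In case (G), the Mecke formula bounds the left side by $\int_J\E[3^{n+1}\gap(\tau\cup\{s\})^{-3/4}]\,ds$. Here $\gap^{-3/4}$ is at most $1$ plus the sum of $|t-t'|^{-3/4}$ over pairs of distinct points. Given $n$, the points of $\tau$ are independent and uniform, so this sum has mean at most $c(n+1)^2$. This proves \eqref{eq:gap}.

\begin{lemma}\label{lem:nondeg}
Let $\mu$ be the law of a history built as in \eqref{eq:effective}, with $m(\tau_k;x)$ replaced by any measurable function $m_k$ of $(\tau,\s_0,h_1,\s_1,\dots,h_{k-1},\s_{k-1})$. Suppose that $C(t,s)=\int\s(t)\s(s)\,d\mu$.
\begin{enumerate}[label=(\roman*)]
\item In case {\rm(G)}, the vectors $v^t:=(\xi''(C(t,\tau_k)))_{k\le n}$ satisfy $|M_\tau v^t|\le c$ for all $t$ and $\tau$.
\item In case {\rm(G)}, assume that $m_1$ is essentially bounded on $\{n=1\}$. Then in both cases $K_\tau\succeq c^{-1}B_\tau$ for $\pi$-almost every $\tau$, and
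\begin{equation}\label{eq:score}
\E\big[\,|K_\tau^{-1}G|_1\,\big|\,\tau\big]\le c\,n\gap(\tau)^{-1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Powers of $C$ are taken entrywise.

(i) The histories with $n=0$ have mass $e^{-T}$ and constant paths. Hence $C-e^{-T}$ is a positive semidefinite kernel. By the Schur product theorem, $C^{p-1}\succeq e^{-T}C^{p-2}$ for $p\ge2$. It follows that
\begin{equation}\label{eq:schur}
\xi''(C)\preceq c\,\xi'(C)\qquad\text{and}\qquad C\preceq c\,\xi'(C).
\end{equation}
The Cauchy--Schwarz inequality for the kernel $\xi''(C)$ now gives $v^t(v^t)^\top\preceq cK_\tau$. Conjugating by $M$ yields $|Mv^t|^2\le c$.

(ii) \emph{Case {\rm(G)}.} Given $n=1$, $\tau_1$ and $\s_0$, the field $h_1$ is Gaussian with variance $\xi'(1)$ and bounded mean. By \ref{H2}, the spin then flips with probability at least $c^{-1}$. Take times $t_k$ and real numbers $\alpha_k$, and put $\alpha_*=\sum_k\alpha_k$ and $\alpha(s)=\sum_{k:\,t_k>s}\alpha_k$. Keeping only the histories with $n=0$, and those with $n=1$ and a flip, we find
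\[
\sum_{k,l}\alpha_k\alpha_lC(t_k,t_l)\ge e^{-T}\Big(\alpha_*^2+c^{-1}\int_0^T(\alpha_*-2\alpha(s))^2ds\Big)\ge c^{-1}\Big(\alpha_*^2+\int_0^T\alpha(s)^2ds\Big).
\]
The last bracket equals $\sum_{k,l}\alpha_k\alpha_l(1+t_k\wedge t_l)$. We conclude by \eqref{eq:schur}.

\emph{Case {\rm(S)}.} Let $\Gamma_\theta(i,j)=\E[\s_i\s_j\,|\,\tau_1=\theta]$. For every $\theta\in[0,1]$ and $1\le i,j\le T$,
\begin{equation}\label{eq:scanC}
C(\theta+i-1,\theta+j-1)=\int_0^\theta\Gamma_{\theta'}(i,j)\,d\theta'+\int_\theta^1\Gamma_{\theta'}(i-1,j-1)\,d\theta'.
\end{equation}
By the Schur product theorem, if a correlation matrix is $\succeq\lambda\,\mathrm{Id}$, then its entrywise image under $\xi'$ is $\succeq\lambda\xi'(1)\,\mathrm{Id}$.

We show by induction on $k\le T$ that $(\s_0,\dots,\s_k)$ has full support given $\tau_1=\theta$, for almost every $\theta$. This is clear for $k=0$. If it holds for $k-1$, then the last term of \eqref{eq:scanC} shows that the leading $k\times k$ block of $K_\tau$ is positive definite for $\theta<1$. So $h_k$ is a non-degenerate Gaussian variable given the past. By \ref{H2}, both values of $\s_k$ have positive conditional probability, which completes the induction.

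Thus $\Gamma_\theta$ is positive definite for almost every $\theta$. The matrix \eqref{eq:scanC} is therefore positive definite for every $\theta\in[0,1]$, and uniformly so by continuity. Since $B_\tau$ is bounded, $K_\tau\succeq c^{-1}B_\tau$.

In both cases, the conditional variance of $(K_\tau^{-1}G)_k$ is $(K_\tau^{-1})_{kk}\le c(B_\tau^{-1})_{kk}\le2c/\gap(\tau)$. This gives \eqref{eq:score}.
\end{proof}

\subsection{Zeros of the rate function: proof of Proposition~\ref{prop:zeros}}
Fix $\mu$ with $I(\mu)<\infty$, and let $C=C_\nu$. In this proof $\E$ is expectation under $\mu$, and a bar denotes conditional expectation given $x$. The \emph{test functions} are the elements of $\bigcup_rL^2_r(\nu)$. Put $\CG_j:=\{\tau:n\le j,\ \|M_\tau\|\le j\}$; these sets increase to the set of all schedules.

\emph{Step 1: comparison with the process without reaction.} By Lemma~\ref{lem:positive}, $\langle y,u\rangle-\frac P2\langle y,Ky\rangle\le I^0(\mu)$ for every test function $y$. Taking $y(x)\in\ker K_\tau$ shows that $u(x)$ lies in the range of $K_\tau$. Hence so does $h$, almost surely, and $h=Lz$ with $z:=Mh$. Taking $y=P^{-1}\one_{\CG_j}M^\top\bar z$ and letting $j\to\infty$ shows that $\E|\bar z|^2<\infty$.

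Let $Q$ be the law of the effective process of $(C,0)$, that is,
\[
Q(dx,dh)=e^{b+V}\,\Pi(dx)\,\CN(0,K_\tau)(dh).
\]
The function $V$ is $\mu$-integrable, and $\Ent(\mu_x|\CN(0,K_\tau))=\Ent(\mu_x|\CN(u,K_\tau))+\frac12|\bar z|^2$. So $\Ent(\mu|Q)$ is finite, and
\begin{equation}\label{eq:IQ}
I(\mu)=\Ent(\mu|Q)-\frac12\E|\bar z|^2+\sup_y\Big\{\langle y,u\rangle-\frac12\langle y,Sy\rangle\Big\}.
\end{equation}

\emph{Step 2: drift and innovations.} We use a discrete form of F\"ollmer's decomposition of entropy \cite{Fol}. Let $\CF_k$ be generated by $(\tau,\s_0,h_1,\s_1,\dots,h_k,\s_k)$. Under $Q$ and given $\CF_{k-1}$, the variable $z_k$ is standard Gaussian if $k$ is a pivot, and zero otherwise. Thus $\int e^{|z|^2/4}dQ<\infty$, and the entropy inequality gives $\E|z|^2<\infty$. Set
\[
a_k:=\E[z_k\,|\,\CF_{k-1}],\qquad\zeta:=z-a.
\]
Define $Q^a$ like $Q$, except that $z_k$ has conditional law $\CN(a_k,1)$ at each pivot. Then $dQ^a/dQ=\exp(a\cdot z-|a|^2/2)$. Since $\E[a\cdot z]=\E|a|^2$,
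\begin{equation}\label{eq:follmer}
\Ent(\mu|Q)=\Ent(\mu|Q^a)+\frac12\E|a|^2.
\end{equation}

\emph{Step 3: causality.} Consider the test functions $y^j:=\one_{\CG_j}M^\top\bar\zeta$ and the finite signed measures
\begin{equation}\label{eq:Rj}
R_j(t,\cdot):=\E\Big[\s(t)\sum_ky^j_k\delta_{\tau_k}\Big]=\E\Big[\one_{\CG_j}\s(t)\sum_l\zeta_l\sum_{k\le l}M_{lk}\delta_{\tau_k}\Big].
\end{equation}
On $\{\tau_l\ge t\}$, the spin $\s(t)$ is $\CF_{l-1}$-measurable, so the $l$-th term has mean zero. Hence $R_j(t,\cdot)$ is carried by $[0,t)$. It follows that
\begin{equation}\label{eq:causal}
\langle y^j,Ay^j\rangle=\iint\sum_{k,l}y_k^j(x)\,y_l^j(x')\,\xi''(C(\tau_k,\tau_l'))\,\s'(\tau_k)\,\s(\tau_l')\,\nu(dx)\,\nu(dx')=0.
\end{equation}
Indeed, in the terms with $\tau_l'\ge\tau_k$, integration over $x'$ produces an integral against $R_j(\tau_k,\cdot)$ over $[\tau_k,T]$, which vanishes. In the other terms, integrate over $x$ first.

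\emph{Step 4: a lower bound for $I$.} Let $y$ be a test function, and insert $y^j+y$ in \eqref{eq:IQ}. Since $u=L\bar z$ and $L^\top y^j=\one_{\CG_j}\bar\zeta$, identities \eqref{eq:follmer} and \eqref{eq:causal} give
\[
I(\mu)\ge\Ent(\mu|Q^a)+\frac12\E|a|^2-\frac12\E\big|\bar z-\one_{\CG_j}\bar\zeta-L^\top y\big|^2-\langle y,Ay^j\rangle-\frac12\langle y,Ay\rangle.
\]
As $j\to\infty$, we have $\one_{\CG_j}\bar\zeta\to\bar\zeta$ in $L^2$. By Lemma~\ref{lem:positive}, the limit $\Lambda(y):=\lim_j\langle y,Ay^j\rangle$ exists, and it is linear in $y$. Using $\bar z-\bar\zeta=\bar a$ and expanding the square, we obtain
\begin{equation}\label{eq:three}
I(\mu)\ge\Ent(\mu|Q^a)+\frac12\E|a-\bar a|^2+\sup_y\Big\{\langle y,L\bar a\rangle-\Lambda(y)-\frac12\langle y,Sy\rangle\Big\}.
\end{equation}
All three terms are non-negative, so $I(\mu)\ge0$.

\emph{Step 5: the equations.} Suppose that $I(\mu)=0$. Then $\mu=Q^a$ and $a=\bar a$. Replacing $y$ by $\eps y$ in \eqref{eq:three} and letting $\eps\to0$ from both sides gives
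\begin{equation}\label{eq:weak}
\langle y,La\rangle=\Lambda(y)=\lim_j\E\Big[\sum_ky_k\int\xi''(C(\tau_k,s))\,\s(s)\,R_j(\tau_k,ds)\Big]
\end{equation}
for every test function $y$. Under $Q^a$, the $\zeta_k$ at the pivots are standard Gaussian given $\CF_{k-1}$. So $\mu$ has the form required in Lemma~\ref{lem:nondeg}, with $G=L\zeta$ and $m_k=(La)_k$.

In case (G), part (i) of that lemma gives, for all $t$ and $j$,
\begin{equation}\label{eq:onsager}
\Big|\int\xi''(C(t,s))\,R_j(t,ds)\Big|=\big|\E\big[\one_{\CG_j}\s(t)\;\zeta\cdot Mv^t\big]\big|\le c.
\end{equation}
On $\{n=1\}$ we have $\s(s)=\s_0$ for $s<\tau_1$. By \eqref{eq:weak} and \eqref{eq:onsager}, $|\E[y_1m_1]|\le c\,\E|y_1|$ for all $y$ carried by $\{n=1\}$. Thus $|m_1|\le c$ there.

So part (ii) applies in both cases. The matrix $K_\tau$ is invertible, and $K_\tau^{-1}G=M^\top\zeta$ is integrable by \eqref{eq:score} and \eqref{eq:gap}. Define $R$ by the second formula in \eqref{eq:DMFT}. Then $R_j(t,\cdot)\to R(t,\cdot)$ in total variation, uniformly in $t$, so $R(t,\cdot)$ is carried by $[0,t)$. Since $La$ is a function of $x$, \eqref{eq:weak} yields $(La)_k=m(\tau_k;x)$ almost surely. Hence $\mu$ is the law of the effective process of $(C,R)$, and \eqref{eq:DMFT} holds. \qed

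\subsection{Uniqueness: proof of Proposition~\ref{prop:unique}}

\emph{Step 1: regularity of a solution.} Let $(C,R)$ be a solution, and put $\zeta=MG$. Then \eqref{eq:Rj} holds with $R$ in place of $R_j$ and without the indicator. In case (G) so does \eqref{eq:onsager}, and hence $m(\tau_1;x)$ is bounded on $\{n=1\}$. Lemma~\ref{lem:nondeg} gives $K_\tau\succeq c^{-1}B_\tau$ and \eqref{eq:score}.

For $t<t'$, the difference $\s(t')-\s(t)$ vanishes unless $\tau$ meets $[t,t')$. By \eqref{eq:gap} and \eqref{eq:score}, $C$ is therefore Lipschitz in each variable, and $t\mapsto R(t,\cdot)$ is Lipschitz in total variation. As in \eqref{eq:Rj}, the terms with $\tau_l\ge t$ do not contribute to $R(t,\cdot)$. So for $t,s\le t_1$, the equations \eqref{eq:DMFT} remain true when the updates after time $t_1$ are deleted.

\emph{Step 2: two solutions on a short interval.} Let $(\tilde C,\tilde R)$ be a second solution, and mark its objects with a tilde. Let $t_0$ be the largest time such that $C=\tilde C$ on $[0,t_0]^2$ and $R(t,\cdot)=\tilde R(t,\cdot)$ for $t\le t_0$. It exists by continuity, since both conditions hold at time $0$.

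Suppose that $t_0<T$. Let $t_1=t_0+\delta\le T$ with $0<\delta\le1$, and delete the updates after $t_1$. This does not increase $n$ or decrease $\gap(\tau)$. Let $\eps<\infty$ be the sum of the Lipschitz constants, on $[0,t_1]$, of $C-\tilde C$ in each variable and of $t\mapsto(R-\tilde R)(t,\cdot)$. We shall prove that
\begin{equation}\label{eq:contract}
\eps\le c\,\delta^{1/4}\eps,
\end{equation}
with $c$ independent of $\delta$. For small $\delta$ this forces $\eps=0$, which contradicts the definition of $t_0$.

Since $\xi$ is a polynomial, $\xi'(C)-\xi'(\tilde C)$ and $\xi''(C)-\xi''(\tilde C)$ are products of $C-\tilde C$ with bounded Lipschitz functions. They are thus $c\eps$-Lipschitz in each variable. They vanish on $[0,t_0]^2$, so they are bounded by $c\eps\delta$. By \eqref{eq:Km}, for each fixed $x$ the function $t\mapsto m(t;x)-\tilde m(t;x)$ is also $c\eps$-Lipschitz and bounded by $c\eps\delta$.

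Fix $x$, and write $\mathbf m=(m(\tau_k;x))_k$. Define the matrix $D$ by $(Df)_1=f_1/\sqrt{d_1}$ and $(Df)_k=(f_k-f_{k-1})/\sqrt{d_k}$. Then $DB_\tau D^\top=\mathrm{Id}$, so $DK_\tau D^\top$ and $D\tilde K_\tau D^\top$ are $\succeq c^{-1}\mathrm{Id}$. The preceding bounds give
\[
\big|(D(K_\tau-\tilde K_\tau)D^\top)_{kl}\big|\le c\eps\,\frac{\min(d_k,d_l,\delta)}{\sqrt{d_kd_l}},\qquad\big|(D(\mathbf m-\tilde{\mathbf m}))_k\big|\le c\eps\,\frac{\min(d_k,\delta)}{\sqrt{d_k}}.
\]
The first fraction is at most $\min(1,\delta/\gap(\tau))$, and the second is at most $\sqrt\delta$. So all these entries are bounded by
\[
\eta:=c\eps\,\big(\delta/\gap(\tau)\big)^{1/4}.
\]

\emph{Step 3: Gaussian smoothing.} Let $\psi_0$ and $\psi_1$ be the densities of $\CN(D\mathbf m,DK_\tau D^\top)$ and $\CN(D\tilde{\mathbf m},D\tilde K_\tau D^\top)$. For $\lambda\in[0,1]$, let $\psi_\lambda$ be the Gaussian density with linearly interpolated mean and covariance. Each $\psi_\lambda$ is the convolution of a probability measure with $\CN(0,c^{-1}\mathrm{Id})$. So its partial derivatives of order at most three have $L^1$ norm at most $c$, whatever $n$ is. Moreover,
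\[
\frac{d}{d\lambda}\psi_\lambda=\frac12\sum_{k,l}\big(D(\tilde K_\tau-K_\tau)D^\top\big)_{kl}\,\partial_k\partial_l\psi_\lambda-\sum_k\big(D(\tilde{\mathbf m}-\mathbf m)\big)_k\,\partial_k\psi_\lambda.
\]
Hence $\|\psi_0-\psi_1\|_{L^1}+\sum_k\|\partial_k\psi_0-\partial_k\psi_1\|_{L^1}\le cn^3\eta$. The rows of $D$ have $\ell^1$ norm at most $2\gap(\tau)^{-1/2}$. After a change of variables, the densities $\varphi_x$ of $\CN(\mathbf m,K_\tau)$ and $\tilde\varphi_x$ of $\CN(\tilde{\mathbf m},\tilde K_\tau)$ satisfy
\begin{equation}\label{eq:L1}
\int\big(|\varphi_x-\tilde\varphi_x|+|\nabla\varphi_x-\nabla\tilde\varphi_x|_1\big)\,dh\le c\,n^3\gap(\tau)^{-3/4}\,\delta^{1/4}\eps.
\end{equation}

Given $\tau$, the pair $(\s,h)$ of the effective process has density $\frac12e^{V(x,h)}\varphi_x(h)$, and $K_\tau^{-1}G=-\nabla\log\varphi_x(h)$. So for a function $F$ of $x$,
\[
\E[F\,|\,\tau]=\frac12\sum_\s F(x)\int e^V\varphi_x\,dh,\qquad\E[F\,K_\tau^{-1}G\,|\,\tau]=-\frac12\sum_\s F(x)\int e^V\,\nabla\varphi_x\,dh.
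\]
The factor $e^V\le1$ is the same for both solutions, and each sum has $2^{n+1}$ terms. Let $|F|\le2$. By \eqref{eq:L1}, these conditional expectations differ from their counterparts for $(\tilde C,\tilde R)$ by at most $c\,3^n\gap(\tau)^{-3/4}\delta^{1/4}\eps$ in $\ell^1$ norm.

Take $F=(\s(t')-\s(t))\s(s)$ in the first formula and $F=\s(t')-\s(t)$ in the second. Both vanish unless $\tau$ meets $[t,t')$. By \eqref{eq:DMFT} and \eqref{eq:gap}, the increments of $C-\tilde C$ and of $R-\tilde R$ between $t$ and $t'$ are at most $c\,\delta^{1/4}\eps\,|t'-t|$. This is \eqref{eq:contract}. \qed

\appendix
\section{Appendix}

\subsection{Large deviation tools}
All spaces below are Polish, and all LDPs have speed $N$. The first statement is a special case of \cite[Theorem~3.5]{DG}.

\begin{proposition}\label{prop:sanov}
Let $\theta_i^N$ be deterministic points with $N^{-1}\sum_i\delta_{\theta^N_i}\to\lambda$, and let $Z_i$ be independent with common law $\gamma$. Then $N^{-1}\sum_i\delta_{(\theta_i^N,Z_i)}$ satisfies the LDP. Its rate function is good, and equals $\Ent(\,\cdot\,|\lambda\otimes\gamma)$ on measures with first marginal $\lambda$, and $+\infty$ elsewhere.
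\end{proposition}

The next two are standard variants of the contraction principle and of Varadhan's lemma.

\begin{proposition}\label{prop:contraction}
Let $(\kappa_N)$ satisfy the LDP with good rate function $\CJ$. Let $F_\rho$ be increasing closed sets whose union contains every $\kappa_N$, and let $\Theta$ be a map on this union such that $\Theta(\kappa_N)$ is measurable. Assume that
\begin{itemize}
\item every level set of $\CJ$ lies in some $F_\rho$;
\item $\limsup_NN^{-1}\log\PP(\kappa_N\notin F_\rho)\to-\infty$ as $\rho\to\infty$;
\item each restriction $\Theta|_{F_\rho}$ is continuous at the points where $\CJ<\infty$.
\end{itemize}
Then $\Theta(\kappa_N)$ satisfies the LDP with good rate function $\mu\mapsto\inf\{\CJ(\kappa):\Theta(\kappa)=\mu\}$.
\end{proposition}

\begin{proof}
The new level sets are continuous images of those of $\CJ$, so they are compact. If $F$ is closed, every point of finite rate in the closure of $\Theta^{-1}(F)\cap F_\rho$ belongs to $\Theta^{-1}(F)$. This gives the upper bound as $\rho\to\infty$. Let $O$ be open, with $\Theta(\kappa)\in O$ and $\CJ(\kappa)<\infty$. For large $\rho$ there is an open $U\ni\kappa$ with $\Theta(U\cap F_\rho)\subset O$. Then $\PP(\Theta(\kappa_N)\in O)\ge\PP(\kappa_N\in U)-\PP(\kappa_N\notin F_\rho)$, which gives the lower bound.
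\end{proof}

\begin{proposition}\label{prop:varadhan}
Let $(\mu_N)$ satisfy the LDP with good rate function $I^0$. Let $\Phi$ be upper semicontinuous with values in $[-\infty,0]$, and let $F$ be closed. Then
\[
\limsup_{N\to\infty}\frac1N\log\E\big[\one_F(\mu_N)\,e^{N\Phi(\mu_N)}\big]\le\sup_F(\Phi-I^0).
\]
\end{proposition}

\begin{proof}
The function equal to $\max(\Phi,-\rho)$ on $F$ and to $-\rho$ elsewhere is bounded and upper semicontinuous. Apply \cite[Lemma~4.3.6]{DZ} to it, and let $\rho\to\infty$.
\end{proof}

\subsection{Notation}
\begin{center}
\begin{tabular}{c|l}
\multicolumn{2}{c}{\textbf{Model}}\\
$\xi$, $w$, $\pi$ & covariance polynomial, update rule, law of the schedule\\
$x=(\tau,\s)$, $\omega=(x,h)$ & spin history and history, with $n$ updates\\
$\mu_N$, $\mu_*$ & empirical measure and its limit\\
$C$, $R$, $K_\tau$, $m$ & correlation, response, noise covariance, reaction term\\
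\multicolumn{2}{c}{\rule{0pt}{3ex}\textbf{Large deviations}}\\
$\PP^0$, $\Pi$, $V$ & prior, prior law of a spin history, log-likelihood\\
$S=K+A$ & covariance operator, see \eqref{eq:S}\\
$\CJ$, $I^0$, $I$ & rate functions of $\kappa_N$, of $\mu_N$ under $\PP^0$, and of $\mu_N$ under $\PP$\\
$L$, $M$, $B_\tau$ & Cholesky factor of $K_\tau$, its inverse on the pivots, Brownian covariance
\end{tabular}
\end{center}

\end{document}
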